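\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Harnack inequality and Bernstein theorem]{Harnack Inequality for Linearized Hessian Equations and a Parabolic Bernstein Theorem without Growth Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linearized $k$-Hessian equation
\begin{equation}
 S_k^{ij}(D^2u)\,v_{ij}=0
\end{equation}
at a convex function $u$ on $\R^n$ for which $S_k(D^2u)$ lies between two positive constants. For $k=n$, its Harnack inequality is due to Caffarelli-Guti\'errez. We prove it for every $k$, on suitably truncated sub-level sets and with constants independent of their shape. We then show that every convex ancient solution of
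\begin{equation}
 u_t=\Psi(S_k(D^2u)),\qquad \Psi'>0,
\end{equation}
obeying the same bounds is a quadratic polynomial in $x$ plus a multiple of $t$. This removes the quadratic growth condition from the Bernstein theorem of Nakamori-Takimoto, and it requires no concavity of the equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a symmetric $n\times n$ matrix $M$ and $1\le k\le n$, let $S_k(M)$ be the $k$-th elementary symmetric function of its eigenvalues, or equivalently the sum of its principal minors of order $k$. Put $S_k^{ij}=\partial S_k/\partial M_{ij}$. The linearization of the $k$-Hessian operator at a function $u$ is
\begin{equation}\label{e1.1}
 L_uv\equiv S_k^{ij}(D^2u)v_{ij}=\partial_i\big(S_k^{ij}(D^2u)v_j\big),
\end{equation}
where the second equality is Reilly's identity \cite{R}. Given $\Lambda\ge1$, we denote by $\cP$ the class of smooth convex functions on $\R^n$ with
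\begin{equation}\label{e1.2}
 \Lambda^{-1}\le S_k(D^2u)\le\Lambda .
\end{equation}
For $u\in\cP$, $x\in\R^n$ and $h>0$, write
$$
 u_x(y)\equiv u(y)-u(x)-Du(x)\cdot(y-x),\qquad \Omega_h(x)\equiv\{y\in\R^n\mid u_x(y)<h\}.
$$
The operator $L_u$ is elliptic, but for $k\ge2$ the bounds \eqref{e1.2} do not control its ellipticity ratio.

When $k=1$, $L_u$ is the Laplacian. When $k=n$, it is the linearized Monge-Amp\`ere operator, for which Caffarelli-Guti\'errez \cite{CG} proved the following.

\begin{theo}\label{t1.1}
Let $k=n$ and $u\in\cP$. There are constants $\theta,C>0$, depending only on $n$ and $\Lambda$, such that every nonnegative solution of $L_uv=0$ in $\Omega_h(x)$ satisfies $\sup_{\Omega_{\theta h}(x)}v\le C\inf_{\Omega_{\theta h}(x)}v$.
\end{theo}

This theorem is a basic tool in the solution of the affine Bernstein problem for surfaces \cite{TW}, and Huang \cite{H} gave a parabolic version. Both proofs depend on affine invariance, which is lost for $2\le k\le n-1$. We know of no counterpart of Theorem \ref{t1.1} in that range.

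The same gap appears in the Bernstein problem for the parabolic equation
\begin{equation}\label{e1.3}
 u_t=\Psi(S_k(D^2u))\quad\text{in }\R^n\times(-\infty,0].
\end{equation}
For $k=n$ and $\Psi(s)=-1/s$, Guti\'errez-Huang \cite{GH} classified the convex solutions satisfying \eqref{e1.2}, with no growth assumption; see \cite{XB} for other $\Psi$. For $k<n$, Nakamori-Takimoto \cite{NT} needed one more hypothesis.

\begin{theo}\label{t1.2}
Let $u$ be a smooth solution of $-u_tS_k(D^2u)=1$ in $\R^n\times(-\infty,0]$, strictly convex in $x$, with $-u_t$ between two positive constants. If $u(\cdot,0)$ has quadratic growth at infinity, then $u=P(x)+ct$ for a quadratic polynomial $P$ and a constant $c$.
\end{theo}

The later versions known to us \cite{BQTW,HSXZ} weaken the convexity but keep a growth condition. In the stationary problem $S_k(D^2u)=1$, such a condition goes back to Bao-Chen-Guan-Ji \cite{BCGJ}. Du \cite{D} replaced it by conditions on the shape or the volume of sub-level sets. For convex solutions it was removed by Chang-Yuan \cite{CY} when $k=2$, and recently by Zhou-Zhu \cite{ZZ} for all $k$. Further recent stationary results are in \cite{HJ,QYZZ}. These theorems do not apply to a time slice of \eqref{e1.3}, where $S_k(D^2u)$ is only known to satisfy \eqref{e1.2}.

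Our first purpose is to extend Theorem \ref{t1.1} to all $k$. The sets $\Omega_h(x)$ cannot serve as they stand. For example, take $k<n$ and $u=\frac12(x_1^2+\dots+x_k^2)$. Then $v=e^{x_n/\sqrt k}\cos x_1$ is a positive solution in the cylinder $\Omega_{1/2}(0)$, and it is unbounded on every smaller sub-level set. We therefore cut off the long directions. Let
$$
 D_h(x)\equiv\Omega_h(x)-\Omega_h(x)
$$
be the difference body. Let $\rho_h(x)$ be the supremum of the radii of the $(n-k+1)$-dimensional balls centered at $0$ and contained in $D_h(x)$. Define
\begin{equation}\label{e1.4}
 Q_h(x)\equiv\Omega_h(x)\cap B_{\rho_h(x)}(x),\qquad N_h(x)\equiv D_h(x)\cap B_{\rho_h(x)}(0).
\end{equation}
For $k=n$, $\rho_h(x)$ is the diameter of $\Omega_h(x)$, and so $Q_h(x)=\Omega_h(x)$.

\begin{theo}\label{t1.3}
Let $1\le k\le n$ and $u\in\cP$. There are positive constants $\theta,\sigma,C$, depending only on $n,k,\Lambda$, such that every $v\in C^2(Q_h(x))$ with $L_uv=0$ satisfies
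\begin{equation}\label{e1.5}
 |v(y)-v(z)|\le C\|y-z\|^\sigma\osc_{Q_h(x)}v,\qquad\forall y,z\in Q_{\theta h}(x),
\end{equation}
where $\|\cdot\|$ is the norm with unit ball $N_h(x)$. If $v\ge0$, then
\begin{equation}\label{e1.6}
 \sup_{Q_{\theta h}(x)}v\le C\inf_{Q_{\theta h}(x)}v .
\end{equation}
In particular, every nonnegative solution of $L_uv=0$ on $\R^n$ is constant.
\end{theo}

Our second purpose is to remove the growth condition from Theorem \ref{t1.2}, for an arbitrary increasing speed function.

\begin{theo}\label{t1.4}
Let $1\le k\le n$, and let $\Psi\in C^\infty(0,\infty)$ satisfy $\Psi'>0$. Suppose that $u$ is a smooth solution of \eqref{e1.3} with $u(\cdot,t)\in\cP$ for all $t\le0$. Then $u=P(x)+ct$ for a quadratic polynomial $P$ and a constant $c$.
\end{theo}

This covers $-u_tS_k=1$, $u_t=\log S_k$ and $u_t=S_k^p$ for every $p>0$. We also obtain a Bernstein theorem for fourth order equations.

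\begin{theo}\label{t1.5}
Let $g\in C^\infty(0,\infty)$ be strictly monotone. If $u\in\cP$ and $L_u\big(g(S_k(D^2u))\big)=0$ on $\R^n$, then $u$ is a quadratic polynomial.
\end{theo}

The bounds \eqref{e1.2} cannot be dropped from Theorem \ref{t1.4}, since the convex function $e^{x_1+t}+\frac12(x_2^2+\dots+x_k^2)$ solves $u_t=S_k(D^2u)$. Warren's stationary examples \cite{W} show that convexity cannot in general be relaxed to $k$-admissibility. As in \cite{CG}, our functions $u$ are defined on all of $\R^n$; those given only on a bounded domain are not treated here.

The starting point is an idea of Du \cite[Sections 2 and 6]{D}, who reads off the shape of a sub-level set from quadratic barriers on its John ellipsoid and from the normal image of a cone. Under an additional volume bound, this shows that the set is comparable to a ball. We assume no such bound and allow any eccentricity. The barrier still controls the product of the $k$ shortest axes. The cone argument, applied on $k$-dimensional slices, then shows that the sets \eqref{e1.4} behave like the balls of a doubling metric space.

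Several other ingredients are borrowed. Using sub-level sets as balls is the idea of \cite{CG}, and Poincar\'e inequalities on them were proved for $k=n$ by Maldonado \cite{Ma}. The saddle-shaped barrier of Section 4 follows Mooney \cite{Mo}; see also \cite{CW}. The telescoping and truncation arguments of Section 3 are standard \cite{HK}, as are the De Giorgi iteration and the passage from a growth lemma to a Harnack inequality \cite{La}.

The paper is arranged as follows. Section 2 contains the geometric lemmas, and Section 3 derives Poincar\'e and Faber-Krahn inequalities from them. In Section 4 we prove a parabolic growth lemma and Theorem \ref{t1.3}. Theorems \ref{t1.4} and \ref{t1.5} are proved in Section 5. Positive constants $c,C$ depend only on $n,k,\Lambda$, and any further dependence is shown by a subscript.

\section{Truncated sub-level sets and geometric lemmas}

Fix $u\in\cP$, $x\in\R^n$ and $h>0$. We omit $x$ from the notation when no confusion can arise. The open symmetric convex set $D_h$ is the sum of a subspace and a bounded set. By John's lemma \cite{J}, there are an orthonormal basis $e_1,\dots,e_n$ and numbers $0<b_1\le\dots\le b_n\le\infty$ with
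\begin{equation}\label{e2.1}
 \cE\subset D_h\subset\sqrt n\,\cE,\qquad \cE\equiv\Big\{\sum y_i^2/b_i^2<1\Big\}.
\end{equation}
Every subspace of dimension $n-k+1$ meets $\mathrm{span}(e_1,\dots,e_k)$ nontrivially, so $b_k\le\rho_h\le\sqrt n\,b_k$. Set
$$
 a_i\equiv\min(b_i,b_k),\qquad E\equiv\Big\{\sum y_i^2/a_i^2<1\Big\}.
$$
Then
\begin{equation}\label{e2.2}
 E\subset N_h\subset\sqrt{2n}\,E,\qquad a_1\le\dots\le a_k=\dots=a_n .
\end{equation}

\begin{lemm}\label{l2.1}
One has
\begin{equation}\label{e2.3}
 ch^{k/2}\le a_1\cdots a_k\le Ch^{k/2},
\end{equation}
\begin{equation}\label{e2.4}
 x+cN_h\subset\Omega_h,\qquad \Omega_h+cN_h\subset\Omega_{2h}.
\end{equation}
\end{lemm}

\noindent\textbf{Proof.} For $R>0$, let $E^R$ be the ellipsoid with semi-axes $r_i=\min(b_i,R)$. The closure of $\frac12E^R$ is a compact subset of $D_h$. It therefore lies in $K-K$ for some bounded open convex set $K\subset\Omega_h$. By John's lemma, $K$ contains a translate $z+\frac1{4n}E^R$. Put
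$$
 q(y)=32n^2h\sum(y_i-z_i)^2/r_i^2 .
$$
Then $u_x-q\ge0$ at $z$, while $u_x-q\le-h$ on the boundary of this translate. At an interior maximum of $u_x-q$ we have $0\le D^2u\le D^2q$, and hence
$$
 \Lambda^{-1}\le S_k(D^2q)\le Ch^k(r_1\cdots r_k)^{-2}.
$$
Letting $R\to\infty$ shows that $b_k<\infty$ and gives the upper bound in \eqref{e2.3}.

Next, let $F$ be one of the $k$-planes
$$
 \mathrm{span}(e_1,\dots,e_k),\qquad \mathrm{span}(e_1,\dots,e_{k-1},e_k\pm e_l),\quad l>k.
$$
The ellipsoid $\cE\cap F$ has semi-axes $a_1,\dots,a_{k-1}$ and a last one in $[a_k,\sqrt2a_k]$. Take $s\in\{0,h\}$ and a point $y$ with $u_x(y)\le s$, and set
$$
 f(w)=u_x(y+w)\ \ (w\in F),\qquad\Sigma=\{w\in F\mid f(w)<s+h\}.
$$
Convexity gives $\Omega_{2h}-x\subset2(\Omega_h-x)$, so $\Sigma\subset2\sqrt n(\cE\cap F)$. All principal minors of $D^2u$ are nonnegative in any orthonormal basis. Hence $\det D^2f\le S_k(D^2u)\le\Lambda$.

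Now change variables linearly in $F$ so that $\cE\cap F$ becomes the unit ball. In the new variables,
$$
 \Sigma\subset B_{2\sqrt n},\qquad\det D^2f\le2\Lambda(a_1\cdots a_k)^2 .
$$
Let $d=\mathrm{dist}(0,\partial\Sigma)$. Since $f(0)\le s$ and $f=s+h$ on $\partial\Sigma$, the image $Df(\Sigma)$ contains the interior of the convex set $\{p\mid p\cdot w\le h\ \forall w\in\Sigma\}$. This set contains $B_{h/(2\sqrt n)}$ and a point of norm $h/d$. Therefore
$$
 ch^k/d\le|Df(\Sigma)|\le C(a_1\cdots a_k)^2 .
$$
As $d\le2\sqrt n$, the lower bound in \eqref{e2.3} follows. The upper bound in \eqref{e2.3} gives $d\ge c$.

Thus $\Omega_{s+h}$ contains the points $y\pm ca_ie_i$ for $i\le k$, and the points $y+ca_k(\pm e_k\pm e_l)$ for $l>k$. Their convex hull contains $y+c'E$. In view of \eqref{e2.2}, the choices $(s,y)=(0,x)$ and $s=h$, $y\in\Omega_h$ give \eqref{e2.4}. $\Box$\\

The next lemma compares different heights, centers and functions.

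\begin{lemm}\label{l2.2}
Let $M\ge1$.
\begin{itemize}
\item[(i)] If $s\le h$, then $N_s\subset N_h\subset(h/s)N_s$.
\item[(ii)] $x+MN_h\subset\Omega_{C_Mh}$ and $MN_h\subset N_{C_Mh}$.
\item[(iii)] Let $\tilde u\in\cP$ satisfy $|\tilde u-u|\le Mh$, and let $\tilde N$ denote its sets. For $y\in x+MN_h(x)$,
$$C_M^{-1}N_h(x)\subset\tilde N_h(y)\subset C_MN_h(x).$$
\end{itemize}
\end{lemm}

\noindent\textbf{Proof.} Part (i) follows from $D_s\subset D_h\subset(h/s)D_s$.

The set $N_h(x)$ contains $(n-k+1)$-dimensional balls of every radius below $\rho_h(x)$. Hence, for any $\tilde u\in\cP$, any $y$ and any $s$,
\begin{equation}\label{e2.5}
 MN_h(x)\subset\tilde D_s(y)\ \Longrightarrow\ MN_h(x)\subset\tilde N_s(y).
\end{equation}
By \eqref{e2.4}, (i) and induction, $x+(j+1)cN_h\subset\Omega_{2^jh}$ for all $j\ge0$. This and \eqref{e2.5} prove (ii).

In (iii), part (ii) shows that $\tilde u$ differs from an affine function by at most $C_Mh$ on $y+N_h(x)$. So for $w\in N_h(x)$,
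$$
 \tilde u_y(y+w)\le\tilde u(y+w)+\tilde u(y-w)-2\tilde u(y)<5C_Mh .
$$
By \eqref{e2.5} and (i), $N_h(x)\subset5C_M\tilde N_h(y)$. In particular $x\in y+5MC_M\tilde N_h(y)$. Exchanging $(u,x)$ and $(\tilde u,y)$ now gives the other inclusion. $\Box$\\

It is convenient to work with the symmetric sets
$$K_h(x)\equiv x+N_h(x).$$
By Lemma \ref{l2.2}, they shrink to $x$ as $h\to0$ and exhaust $\R^n$ as $h\to\infty$. Lemmas \ref{l2.1} and \ref{l2.2} also give the following, where $\alpha>0$ depends only on $n,k,\Lambda$:
\begin{gather}
 K_{ch}(x)\subset Q_h(x)\subset K_h(x),\label{e2.6}\\
 |K_s(x)|\ge(s/h)^n|K_h(x)|,\qquad s\le h,\label{e2.7}\\
 N_{cr^\alpha h}(x)\subset rN_h(x),\qquad 0<r\le1,\label{e2.8}\\
 K_h(x)\cap K_h(y)\ne\emptyset\ \Longrightarrow\ K_h(y)\subset K_{Ch}(x).\label{e2.9}
\end{gather}
For \eqref{e2.8}, iterate $2N_h\subset N_{Ch}$. For \eqref{e2.9}, use (iii) to compare both $N_h(x)$ and $N_h(y)$ with $N_h(z)$ at a common point $z$, and then apply (ii).

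\section{Poincar\'e and Faber-Krahn inequalities}

In this section $M\ge1$, and $u,\tilde u\in\cP$ satisfy $|\tilde u-u|\le Mh$. The sets
$$N=N_h(x),\qquad G=x+MN$$
and the axes $a_i$ are those of $u$. The energy density is that of $\tilde u$:
$$
 |\nabla\phi|^2\equiv S_k^{ij}(D^2\tilde u)\phi_i\phi_j .
$$
Later $u$ and $\tilde u$ will be two time slices of one solution.

By Lemma \ref{l2.2}(ii), $\tilde u$ differs from an affine function $\ell$ by at most $C_Mh$ on the box $\{|y_i-x_i|<4nMa_i\}$. By convexity, $|\partial_i(\tilde u-\ell)|\le C_Mh/a_i$ on the half-size box, which contains $G$. On a slice parallel to the coordinates in a set $I$, the integral of the principal minor with index $I$ equals the volume of the gradient image. Hence
\begin{equation}\label{e3.1}
 \fint_G\det(\tilde u_{ij})_{i,j\in I}\le C_M\prod_{i\in I}\frac h{a_i^2},\qquad\forall I\subset\{1,\dots,n\}.
\end{equation}

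\begin{lemm}\label{l3.1}
For every Lipschitz function $\phi$, with mean value $\phi_G$ on $G$,
\begin{equation}\label{e3.2}
 \fint_G|\phi-\phi_G|\le C_M\Big(h\fint_G|\nabla\phi|^2\Big)^{1/2}.
\end{equation}
Moreover, there is a smooth function $0\le\chi\le1$, depending only on $x,E,M$, which equals $1$ on $G$, has compact support in $x+3nMN$, and satisfies
\begin{equation}\label{e3.3}
 \int|\nabla\chi|^2\le C_M|N|/h .
\end{equation}
\end{lemm}

\noindent\textbf{Proof.} Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of $D^2\tilde u$ at a point. By \eqref{e1.2}, $\lambda_1\cdots\lambda_k\ge c$. The eigenvalue of $(S_k^{ij})$ belonging to $\lambda_i$ is at least $\lambda_1\cdots\lambda_k/\max(\lambda_i,\lambda_k)$. So
$$
 (S_k^{ij})\ge cP^{-1},\qquad P\equiv D^2\tilde u+\lambda_kI .
$$
Put $T=\mathrm{diag}(a_1,\dots,a_n)$. The min-max principle gives $\lambda_k\le\sum_{i\ge k}\tilde u_{ii}$. Together with \eqref{e2.2}, this yields
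$$\tr(TPT)\le(n+1)\sum a_i^2\tilde u_{ii}.$$
Consequently
$$
 |TD\phi|^2\le\tr(TPT)\,\langle P^{-1}D\phi,D\phi\rangle\le C\Big(\sum a_i^2\tilde u_{ii}\Big)|\nabla\phi|^2 .
$$
The Euclidean $L^1$ Poincar\'e inequality on the convex set $T^{-1}G$ gives $\fint_G|\phi-\phi_G|\le C_M\fint_G|TD\phi|$. Now \eqref{e3.2} follows from the Cauchy-Schwarz inequality and \eqref{e3.1} with $I=\{i\}$.

Take $\chi$ equal to $1$ on $x+\sqrt{2n}ME$ and supported in $x+2\sqrt{2n}ME$, with $|\chi_i|\le C/a_i$. Then $|\nabla\chi|^2\le C\sum S_k^{ii}/a_i^2$. Here $S_k^{ii}$ is the sum of the principal minors with $|I|=k-1$ and $i\notin I$. For each such $I$, \eqref{e2.3} gives
$$a_i^2\prod_{j\in I}a_j^2\ge(a_1\cdots a_k)^2\ge ch^k .$$
Thus \eqref{e3.1}, with $3nM$ in place of $M$, implies \eqref{e3.3}. $\Box$\\

\begin{lemm}\label{l3.2}
Let $\phi\ge0$ be Lipschitz on $\R^n$ and vanish outside $G$. Then
\begin{equation}\label{e3.4}
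 \int\phi^2\le C_Mh\Big(\frac{|\{\phi>0\}|}{|N|}\Big)^{1/n}\int|\nabla\phi|^2 .
\end{equation}
\end{lemm}

\noindent\textbf{Proof.} By Lemma \ref{l2.2}(iii), we may assume $\tilde u=u$ after enlarging $M$. Put $r=(|\{\phi>0\}|/|N|)^{1/n}\in(0,M]$. By Lemma \ref{l2.2}, there is $s=C_Mrh$ such that $N_s(y)\supset2rN$ for all $y\in G$. In particular, $\phi$ vanishes on at least half of $K_s(y)$.

Fix $y\in G$. Let $m_j$ be the mean of $\phi$ on $K_{2^{-j}s}(y)$, and let
$$
 H(y)=\sup_{0<s'\le s}\fint_{K_{s'}(y)}|\nabla\phi|^2 .
$$
By \eqref{e3.2} and \eqref{e2.7},
$$m_0\le C(sH(y))^{1/2},\qquad|m_{j+1}-m_j|\le C(2^{-j}sH(y))^{1/2}.$$
Since $m_j\to\phi(y)$, we get $\phi(y)^2\le CsH(y)$. The properties \eqref{e2.7} and \eqref{e2.9} allow the usual Vitali covering argument, which gives
$$
 l^2|\{\phi>l\}|\le Cs\int|\nabla\phi|^2,\qquad\forall l>0 .
$$
The same inequality, with the same $s$, holds for $\min\{(\phi-2^j)_+,2^j\}$, $j\in\mathbb Z$. Taking $l=2^{j-1}$, we obtain
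$$
 4^j|\{\phi>2^{j+1}\}|\le Cs\int_{\{2^j<\phi<2^{j+1}\}}|\nabla\phi|^2 .
$$
Summation over $j$ proves \eqref{e3.4}. $\Box$\\

\section{Growth lemma and the proof of Theorem \ref{t1.3}}

Let $u$ be smooth on $\R^n\times[-h,0]$, with
\begin{equation}\label{e4.1}
 u(\cdot,t)\in\cP,\qquad|u_t|\le\Lambda .
\end{equation}
Let $\beta\in C^1(\R)$ satisfy $\Lambda^{-1}\le\beta'\le\Lambda$. We consider classical supersolutions
\begin{equation}\label{e4.2}
 \partial_t\beta(v)\ge L_tv,\qquad L_t\equiv L_{u(\cdot,t)} .
\end{equation}
The class of supersolutions, with $\beta$ allowed to vary, is preserved by $v\mapsto av+b$ for $a>0$. The class of solutions is preserved for all $a\ne0$. All sets below are those of $u(\cdot,0)$, and $N=N_h(x)$. By \eqref{e4.1}, Section 3 applies with $\tilde u=u(\cdot,t)$ for each $t\in[-h,0]$.

\begin{lemm}\label{l4.1}
There are constants $\tau,\varepsilon,\delta\in(0,\frac13)$ and $M_1\ge1$, depending only on $n,k,\Lambda$, with the following property. Let $G=x+M_1N$ and $t_0\in[-3\tau h,-2\tau h]$. If $v\ge0$ satisfies \eqref{e4.2} in $G\times[t_0,0]$ and
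$$
 |\{v(\cdot,t_0)<1\}\cap G|\le\varepsilon|N|,
$$
then $v\ge\delta/4$ on $(x+N)\times[-\tau h,0]$.
\end{lemm}

\noindent\textbf{Proof.} We first construct a barrier. For a nonnegative matrix with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, the $k$-th smallest eigenvalue of $(S_k^{ij})$ is at least $\lambda_1\cdots\lambda_{k-1}$. The trace of $(S_k^{ij})$ is at most $A\lambda_1\cdots\lambda_{k-1}$, where $A=n\binom n{k-1}$. By the min-max principle, in every orthonormal basis,
\begin{equation}\label{e4.3}
 \sum_{i=1}^nS_k^{ii}\le A\sum_{i=1}^kS_k^{ii}.
\end{equation}

Fix $z\in x+N$, and take the basis and the numbers $b_i$ of \eqref{e2.1} for $D_h(z)$. Write $y-z=(y',y'')\in\R^k\times\R^{n-k}$ and set
$$
 q(y)=\delta h\Big(1+\frac{A|y'|^2-|y''|^2}{b_k^2}\Big),\qquad\delta=\frac1{An+3}.
$$
By \eqref{e4.3}, $L_tq\ge0$ for every $t$. On $\overline{\Omega_h(z)}$ we have $|y'|^2\le nb_k^2$, and so $q<h$. Let
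$$U=\{y\in\Omega_h(z)\mid q(y)>u_z(y)\},$$
where $u_z$ is formed from $u(\cdot,0)$. Then $q=u_z$ on $\partial U$, and $|y''|^2\le(1+An)b_k^2$ on $U$. Hence $\overline U\subset z+CN_h(z)$. By Lemma \ref{l2.2}(iii), we can fix $M_1$ so that $\overline U\subset G$ for all $z\in x+N$.

On $\overline U\times[-3\tau h,0]$ define
$$
 h\zeta(y,t)=q(y)-u_z(y)-\big(u(y,t)-u(y,0)\big)-3\tau\Lambda h-(\Lambda+k\Lambda^2)(t+3\tau h).
$$
Then $\zeta\le1$ in $U$ and $\zeta\le0$ on $\partial U$. Since $L_tu=kS_k(D^2u)$, we also have
\begin{equation}\label{e4.4}
 \zeta_t\le-k\Lambda^2/h,\qquad L_t\zeta\ge-k\Lambda/h .
\end{equation}
Fix $\tau$ so small that $\zeta(z,t)\ge\delta/2$ for all $t\in[-3\tau h,0]$.

For $l\ge0$, put $\phi_l=(\zeta-l-v)_+$ in $U$, extended by zero outside. Define
$$
 \cB_l=\int_v^{v+\phi_l}\big(\beta(s)-\beta(v)\big)\,ds,\qquad Y_l(t)=\frac1{|N|}\int_U\cB_l\,dy .
$$
The function $\cB_l$ is nonincreasing in $l$, and $\phi_l^2/(2\Lambda)\le\cB_l\le\Lambda\phi_l^2/2$. By \eqref{e4.2} and \eqref{e4.4},
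\begin{align*}
 \partial_t\cB_l&=\big(\beta(v+\phi_l)-\beta(v)\big)\zeta_t-\phi_l\,\partial_t\beta(v)\\
 &\le-\frac{k\Lambda}h\phi_l-\phi_lL_tv\le\phi_lL_t(\zeta-v).
\end{align*}
Integration by parts gives $|N|Y_l'\le-\int|\nabla\phi_l|^2$. Thus $Y_l$ is nonincreasing in $t$, and Lemma \ref{l3.2} gives, as long as $Y_l>0$,
\begin{equation}\label{e4.5}
 Y_l'\le-\frac ch\Big(\frac{|\{\phi_l>0\}|}{|N|}\Big)^{-1/n}Y_l .
\end{equation}

Set
$$l_j=\frac\delta4(1-2^{-j}),\qquad t_j=t_0+\tau h(1-2^{-j}),\qquad p_j=Y_{l_j}(t_j).$$
Since $\phi_0\le1$, and $\phi_0=0$ where $v\ge1$, we have $p_0\le\Lambda\varepsilon$. Suppose that $p_j\le\Lambda\varepsilon\,2^{-(n+2)j}$. For $t\ge t_j$, Chebyshev's inequality gives
$$|\{\phi_{l_{j+1}}>0\}|\le C4^jp_j|N|\le C\varepsilon2^{-nj}|N| .$$
Integrating \eqref{e4.5} with $l=l_{j+1}$ over $[t_j,t_{j+1}]$, we find
$$p_{j+1}\le p_j\exp(-c\varepsilon^{-1/n}).$$
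If $\varepsilon$ is small enough, this is at most $2^{-(n+2)}p_j$, which closes the induction.

Hence $Y_{\delta/4}(t)=0$ for $t\ge t_0+\tau h$. In particular, $v(z,t)\ge\zeta(z,t)-\delta/4\ge\delta/4$ for $t\in[-\tau h,0]$. $\Box$\\

We now pass from density close to one to any positive density. Put $M_0=3nM_1$.

\begin{prop}\label{p4.1}
Let $0<\mu\le1$, and let $v\ge0$ satisfy \eqref{e4.2} in $(x+M_0N)\times[-3\tau h,0]$. Suppose that
$$
 |\{v(\cdot,t)\ge1\}\cap(x+N)|\ge\mu|N|
$$
for all $t$ in a set $J\subset[-3\tau h,-2\tau h]$ of measure at least $\tau h/2$. Then $v\ge c_\mu>0$ on $(x+N)\times[-\tau h,0]$.
\end{prop}

\noindent\textbf{Proof.} For $0<\eta<\frac14$, put
$$
 \omega(s)=\Big(\frac1{s+\eta}-\frac1{1+\eta}\Big)_+,\qquad
 \Phi(s)=\int_0^s\beta'\omega,\qquad\psi=\Big(\log\frac{1+\eta}{v+\eta}\Big)_+ .
$$
Then $0\le\Phi\le\Lambda\log(1+1/\eta)$. Almost everywhere we have
$$-\omega'(v)|\nabla v|^2=|\nabla\psi|^2,\qquad\omega(v)|\nabla v|\le|\nabla\psi|.$$
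Let $\chi$ be the function of Lemma \ref{l3.1} for $G=x+M_1N$. Multiplying \eqref{e4.2} by $\chi^2\omega(v)$ and integrating, we get
$$
 \frac d{dt}\int\chi^2\Phi(v)\ge\frac12\int\chi^2|\nabla\psi|^2-2\int|\nabla\chi|^2 .
$$
Integrate this over $[-3\tau h,-2\tau h]$ and use \eqref{e3.3}. There is then a time $t_0\in J$ at which
$$h\fint_G|\nabla\psi|^2\le C\log(1/\eta).$$
At that time $\psi$ vanishes on a subset of $G$ of measure at least $\mu|N|$. So \eqref{e3.2} gives $\fint_G\psi\le C\mu^{-1}\sqrt{\log(1/\eta)}$. Since $\psi\ge\log(1/(2\eta))$ where $v<\eta$,
$$
 |\{v(\cdot,t_0)<\eta\}\cap G|\le\frac{C|N|}{\mu\sqrt{\log(1/\eta)}}.
$$
Choose $\eta$ so that the right hand side is at most $\varepsilon|N|$, and apply Lemma \ref{l4.1} to $v/\eta$. $\Box$\\

\begin{prop}\label{p4.2}
If $v$ is a bounded solution of $\partial_t\beta(v)=L_tv$ in $(x+M_0N)\times[-3\tau h,0]$, then
\begin{equation}\label{e4.6}
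 \osc_{(x+N)\times[-\tau h,0]}v\le(1-c)\osc_{(x+M_0N)\times[-3\tau h,0]}v .
\end{equation}
\end{prop}

\noindent\textbf{Proof.} We may normalize $v$ so that its infimum is $0$ and its supremum is $2$. At each time, one of $v$ and $2-v$ is at least $1$ on half of $x+N$. Hence Proposition \ref{p4.1} applies to one of them with $\mu=\frac12$. $\Box$\\

\noindent\textbf{Proof of Theorem \ref{t1.3}.} We use the preceding results with $u,v$ independent of $t$ and $\beta(s)=s$. By Lemma \ref{l2.2}(ii), $y+M_0N_s(y)\subset K_{Cs}(y)$. Iterating \eqref{e4.6}, we obtain $\sigma>0$ such that every solution in $K_s(y)$ satisfies
\begin{equation}\label{e4.13}
 \osc_{K_{rs}(y)}v\le Cr^\sigma\osc_{K_s(y)}v,\qquad0<r\le1 .
\end{equation}
Let $\theta$ be small and $y\in Q_{\theta h}(x)$. Then $K_{\theta h}(y)\subset Q_h(x)$ by \eqref{e2.6} and \eqref{e2.9}. By Lemma \ref{l2.2}, $K_{r\theta h}(y)\supset y+c\theta rN_h(x)$. Thus \eqref{e4.13} implies \eqref{e1.5}.

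Next, by \eqref{e2.7}, we can iterate Proposition \ref{p4.1} with $\mu=2^{-n}$, doubling the height at each step. This gives $\kappa>0$ such that every nonnegative solution in $K_{Cs}(y)$ satisfies
\begin{equation}\label{e4.7}
 \inf_{K_s(y)}v\ge cr^\kappa\inf_{K_{rs}(y)}v,\qquad0<r\le1 .
\end{equation}

By \eqref{e2.6}, for \eqref{e1.6} it suffices to prove $\sup_{x+N}v\le C\inf_{x+N}v$ when $v\ge0$ is a solution in $K_{C_*h}(x)$, with $C_*$ a large constant. We may assume $v\not\equiv0$ on $x+N$. Let $\gamma>0$, and let $y$ maximize $d(y)^\gamma v(y)$ on $x+2\overline N$, where $d(y)=\min\{1,2-\|y-x\|\}$. With $d=d(y)$ and $m=v(y)$,
\begin{equation}\label{e4.8}
 \sup_{x+N}v\le d^\gamma m,\qquad v\le(1-r)^{-\gamma}m\ \text{ in }y+rdN\quad(0<r<1).
\end{equation}
By \eqref{e2.8} and Lemma \ref{l2.2}(iii), $K_s(y)\subset y+\frac d2N$ for $s=cd^\alpha h$. There $0\le v\le2^\gamma m$, so \eqref{e4.13} gives $v\ge m/2$ on $K_{c_\gamma s}(y)$. Since $x+N\subset K_{Ch}(y)$, it follows from \eqref{e4.7} that
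$$
 \inf_{x+N}v\ge c_\gamma d^{\alpha\kappa}m .
$$
The exponents $\alpha$ and $\kappa$ do not depend on $\gamma$. Taking $\gamma=\alpha\kappa$ and using \eqref{e4.8}, we obtain \eqref{e1.6}.

Finally, let $v\ge0$ be a solution on $\R^n$. Apply \eqref{e1.6} to $v-\inf v$ and let $h\to\infty$. This shows that $v$ is constant. $\Box$\\

\section{Ancient solutions and the proofs of Theorems \ref{t1.4} and \ref{t1.5}}

Both theorems will be reduced to the following stationary statement. It is known: it is the J\"orgens-Calabi-Pogorelov theorem for $k=n$, and is due to \cite{CY} for $k=2$ and to \cite{ZZ} for $3\le k\le n-1$. We include a short proof from Lemma \ref{l4.1} so that the paper is self-contained.

\begin{prop}\label{p5.1}
If $u\in\cP$ and $S_k(D^2u)$ is constant, then $u$ is a quadratic polynomial.
\end{prop}

\noindent\textbf{Proof.} Let $N=N_h(0)$. We first claim that every smooth $w\ge0$ with $L_uw\ge0$ satisfies
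\begin{equation}\label{e5.1}
 \sup_Nw\le C\fint_{2N}w .
\end{equation}
Assume $w\not\equiv0$ on $N$, and choose $y,d,m$ for $w$ as in \eqref{e4.8}, with $\gamma=\alpha n$. Fix $r$ so that $(1-r)^{-\gamma}=1+\delta/16$. For $s=cd^\alpha h$ with $c$ small, $y+M_1N_s(y)\subset y+rdN\subset2N$. On this set
$$v=2\Big(1+\frac\delta{16}-\frac wm\Big)$$
is a nonnegative supersolution, and $v(y)=\delta/8<\delta/4$. By Lemma \ref{l4.1}, $v<1$ on a subset of measure at least $\varepsilon|N_s(y)|\ge cd^{\alpha n}|N|$. There $w\ge m/2$. Together with \eqref{e4.8}, this proves \eqref{e5.1}.

The function $S_k^{1/k}$ is concave on the G{\aa}rding cone \cite{CNS}. Differentiating the equation twice therefore gives $L_uu_{ee}\ge0$ for each direction $e$. Apply \eqref{e5.1} to $w=\sum a_i^2u_{ii}$. By \eqref{e3.1},
\begin{equation}\label{e5.2}
 \sum a_i^2u_{ii}\le Ch\quad\text{in }N_h(0).
\end{equation}
Let $\lambda_*>0$ be the $k$-th largest eigenvalue of $D^2u(0)$. Since $\lambda_*\le\sum_{i\ge k}u_{ii}(0)$, \eqref{e5.2} gives $a_k^2\le Ch/\lambda_*$. Then \eqref{e2.3} gives $a_1^2\ge c\lambda_*^{k-1}h$. Returning to \eqref{e5.2}, we find
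$$\Delta u\le C\lambda_*^{1-k}\quad\text{in }N_h(0).$$
This bound is independent of $h$, so $D^2u$ is bounded on $\R^n$. The equation is thus uniformly elliptic and concave. The Evans-Krylov estimate \cite[Theorem 17.14]{GT} gives $[D^2u]_{C^{\alpha'}(B_R)}\le C'R^{-\alpha'}$, with $\alpha'>0$ and $C'$ independent of $R$. Letting $R\to\infty$ completes the proof. $\Box$\\

\noindent\textbf{Proof of Theorem \ref{t1.4}.} The function $v=u_t$ takes values in the compact interval $[\Psi(\Lambda^{-1}),\Psi(\Lambda)]$. Extend $\Psi^{-1}$ from this interval to $\beta\in C^1(\R)$, with $\beta'$ between two positive constants. After enlarging $\Lambda$, the assumptions of Section 4 hold for every $h>0$. Differentiating $\beta(v)=S_k(D^2u)$ in $t$ gives
$$
 \partial_t\beta(v)=L_tv\quad\text{in }\R^n\times(-\infty,0].
$$
The cylinders $N_h(0)\times[-\tau h,0]$ exhaust $\R^n\times(-\infty,0]$ as $h\to\infty$. So Proposition \ref{p4.2} yields $\osc v\le(1-c)\osc v$, where both oscillations are taken over $\R^n\times(-\infty,0]$. Since $v$ is bounded, it equals a constant $c_0$. Hence $u(x,t)=u(x,0)+c_0t$ and $S_k(D^2u(\cdot,0))=\beta(c_0)$. By Proposition \ref{p5.1}, $u(\cdot,0)$ is a quadratic polynomial. $\Box$\\

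\noindent\textbf{Proof of Theorem \ref{t1.5}.} By \eqref{e1.2}, $g(S_k(D^2u))$ is a bounded solution of $L_uv=0$ on $\R^n$. It is constant by Theorem \ref{t1.3}. As $g$ is strictly monotone, $S_k(D^2u)$ is constant, and Proposition \ref{p5.1} applies. $\Box$

\begin{thebibliography}{99}

\bibitem{BCGJ} J. Bao, J. Chen, B. Guan and M. Ji, \emph{Liouville property and regularity of a Hessian quotient equation}, Amer. J. Math. \textbf{125} (2003), 301--316.

\bibitem{BQTW} J. Bao, J. Qiang, Z. Tang and C. Wang, \emph{Interior estimates of derivatives and a Liouville type theorem for parabolic $k$-Hessian equations}, Commun. Pure Appl. Anal. \textbf{22} (2023).

\bibitem{CG} L. Caffarelli and C. Guti\'errez, \emph{Properties of the solutions of the linearized Monge-Amp\`ere equation}, Amer. J. Math. \textbf{119} (1997), 423--465.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.

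\bibitem{CY} S.-Y. A. Chang and Y. Yuan, \emph{A Liouville problem for the sigma-2 equation}, Discrete Contin. Dyn. Syst. \textbf{28} (2010), 659--664.

\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

\bibitem{D} S.-Z. Du, \emph{Necessary and sufficient conditions to Bernstein theorem of a Hessian equation}, arXiv preprint, June 2021.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GH} C. Guti\'errez and Q. Huang, \emph{A generalization of a theorem by Calabi to the parabolic Monge-Amp\`ere equation}, Indiana Univ. Math. J. \textbf{47} (1998), 1459--1480.

\bibitem{HK} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. \textbf{145} (2000).

\bibitem{HSXZ} Y. He, H. Sheng, N. Xiang and J. Zhang, \emph{A Pogorelov estimate and a Liouville-type theorem to parabolic $k$-Hessian equations}, Commun. Contemp. Math. \textbf{24} (2022).

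\bibitem{HJ} J. Hu and H. Jiao, \emph{A Liouville theorem for the real $k$-Hessian equation with a one-sided growth condition}, arXiv:2610.35565.

\bibitem{H} Q. Huang, \emph{Harnack inequality for the linearized parabolic Monge-Amp\`ere equation}, Trans. Amer. Math. Soc. \textbf{351} (1999), 2025--2054.

\bibitem{J} F. John, \emph{Extremum problems with inequalities as subsidiary conditions}, Courant Anniversary Volume, Interscience, 1948, 187--204.

\bibitem{La} E. M. Landis, \emph{Second Order Equations of Elliptic and Parabolic Type}, Amer. Math. Soc., 1998.

\bibitem{Ma} D. Maldonado, \emph{On the $W^{2,1+\varepsilon}$-estimates for the Monge-Amp\`ere equation and related real analysis}, Calc. Var. Partial Differential Equations \textbf{50} (2014).

\bibitem{Mo} C. Mooney, \emph{Strict 2-convexity of convex solutions to the quadratic Hessian equation}, Proc. Amer. Math. Soc. \textbf{149} (2021), 2473--2477.

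\bibitem{NT} S. Nakamori and K. Takimoto, \emph{A Bernstein type theorem for parabolic $k$-Hessian equations}, Nonlinear Anal. \textbf{117} (2015), 211--220.

\bibitem{QYZZ} G. Qiu, J. Yan, X. Zhou and R. Zhu, \emph{Rigidity for semiconvex entire solutions of Hessian quotient equations}, arXiv:2611.31992.

\bibitem{R} R. Reilly, \emph{On the Hessian of a function and the curvatures of its graph}, Michigan Math. J. \textbf{20} (1973), 373--383.

\bibitem{TW} N. Trudinger and X.-J. Wang, \emph{The Bernstein problem for affine maximal hypersurfaces}, Invent. Math. \textbf{140} (2000), 399--422.

\bibitem{W} M. Warren, \emph{Nonpolynomial entire solutions to $\sigma_k$ equations}, Comm. Partial Differential Equations \textbf{41} (2016), 848--853.

\bibitem{XB} J. Xiong and J. Bao, \emph{On J\"orgens, Calabi, and Pogorelov type theorem and isolated singularities of parabolic Monge-Amp\`ere equations}, J. Differential Equations \textbf{250} (2011), 367--385.

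\bibitem{ZZ} X. Zhou and R. Zhu, \emph{Rigidity for convex entire solutions to the $k$-Hessian equation}, arXiv:2609.20445.

\end{thebibliography}

\end{document}
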